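# Node depths in binary search trees under random insertions and deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** A binary search tree with $n$ keys is updated repeatedly by deleting a random key and inserting a fresh random key. For the standard one-sided deletion algorithms we prove that the key of rank $l$ eventually has depth $\sqrt{2/\pi}\,(\sqrt n-\sqrt l)+o(\sqrt n)$. The average depth is therefore asymptotic to $\sqrt{2n/(9\pi)}$, as conjectured by Culberson and Munro. For symmetric deletion we prove that the expected average depth in the steady state is $\frac{3\sqrt3}{\pi}\log n+O(1)$. Symmetric deletions thus make the tree better than a random binary search tree, as Eppinger observed experimentally in 1983.

## 1. Introduction

Let $X_{n,l}$ be the depth of the key of rank $l$ in a binary search tree with $n$ keys. For trees built by random insertions alone, Arora and Dent [1] showed that $EX_{n,l}=H_l+H_{n+1-l}-2$, where $H_k$ is the $k$th harmonic number. The expected average depth is then $2\log n+O(1)$. Grübel and Stefanoski [9] and Devroye and Neininger [6] found the asymptotic distribution of $X_{n,l}$. We study the depth, and its dependence on the key, when keys are also deleted.

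### The model

An *update* deletes a uniformly chosen key and then inserts a new key, drawn independently from a fixed continuous distribution.

Hibbard's *successor deletion* of a key $x$ ([10]; Algorithm 6.2.2D in [13]) works as follows. If the node of $x$ has an empty right subtree, it is replaced by its left subtree. Otherwise the successor of $x$ is moved into this node, and the successor's old node is replaced by its right subtree. *Predecessor deletion* is the mirror image. We consider four rules.

- **Hibbard's rule:** always use successor deletion.
- **The textbook rule:** if the node has an empty left subtree, replace it by its right subtree. Otherwise use successor deletion.
- **The random rule:** choose successor or predecessor deletion by a fair coin.
- **The alternating rule:** use the two alternately.

The first two rules are *one-sided* and the last two are *symmetric*.

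### Previous results

Hibbard [10] proved that one random deletion from a random tree leaves a tree of random shape. Knott [12] discovered that this fails once further insertions follow. Jonassen and Knuth [11] analysed the process exactly for trees with at most three keys, and Baeza-Yates [3] for four.

Eppinger's simulations [7] indicated that one-sided deletion eventually makes large trees worse than random, while symmetric deletion reduces the path length to about 88% of that of a random tree. Culberson and Munro [5] proved that one-sided deletion gives average depth $\Theta(\sqrt n)$ in a simplified model, in which the deleted key itself is reinserted. For the actual process, their heuristic analysis and simulations [4] led to the conjectured value $\sqrt{2n/(9\pi)}$.

Knuth [13, §6.2.2] records this conjecture and notes that the symmetric behaviour lacks a theoretical explanation. Panny [14] gives the history. To my knowledge, even the order of the average depth had not been proved for any of the four rules.

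### New results

**Theorem 1.** *Use either one-sided rule, start from any tree with $n$ keys, and perform at least $5n^2$ updates. Then, uniformly in the initial tree and the number of updates,*
$$\max_{1\le l\le n}E\left|X_{n,l}-\sqrt{2/\pi}\,\big(\sqrt n-\sqrt l\big)\right|=o(\sqrt n).$$
*In particular, the average depth divided by $\sqrt{2n/(9\pi)}$ tends to $1$ in $L^1$.*

**Theorem 2.** *Under either symmetric rule, in the steady state and uniformly in $l$,*
$$EX_{n,l}=\frac{3\sqrt3}{\pi}\log n+O\left(1+\log\frac{n}{\min(l,n+1-l)}\right).$$
*In particular, the expected internal path length is $\frac{3\sqrt3}{\pi}\,n\log n+O(n)$.*

The steady state is the limit law as the number of updates tends to infinity. For the alternating rule the limit is taken along either parity. The limiting ratio to the path length of a random tree is $3\sqrt3/(2\pi)\approx0.827$, with a finite-size correction $O(1/\log n)$.

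### Method

We show that the tree is the genealogy of a system of coalescing walks in a changing random environment. Under one-sided deletion the walks drift into the boundary, and each arrival adds a node to the leftmost path. Under symmetric deletion, ancestry is decided by which two of three walks meet first. This is an exit problem for a wedge of angle $\pi/3$.

The picture of the leftmost path as drifting, colliding particles is due to Culberson and Munro [4, 5]. The duality below is of the kind introduced by Arratia [2], and the martingale construction follows Gordin's idea [8]. No results of these papers are assumed.

Throughout, $n$ is large. Constants $c,C>0$ may change from line to line and do not depend on $n$ or on the initial state. We write $\|\cdot\|_q$ for the $L^q$ norm.

## 2. The tree is a genealogy

Take the keys uniform on $(0,n)$ and keep them in $n$ slots. An update resamples a random slot. With independent uniform keys this process is stationary and reversible, and we extend it to the infinite past. Place the updates at the points of a Poisson process of rate $n$, and let $t$ denote time *before* the present.

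As $t$ increases, the slots *ring* independently at rate 1. At a ring, the slot's key *dies* (an insertion is undone). Immediately afterwards a uniform key is *born* (a deletion is undone). Each birth carries a *coin*, which says "left" for a successor deletion and "right" for a predecessor deletion. For the textbook rule we use the coins of Hibbard's rule.

The present keys $x_1<\dots<x_n$ cut $(0,n)$ into gaps numbered $0,\dots,n$. "Key $j$" means $x_j$. Each gap has a *lineage*, a gap-valued process defined as follows. When an endpoint dies, the gap merges with its neighbour. When a key is born inside it, the gap becomes its left or right part according to the coin. Lineages never cross, and they stay together once they meet. Let $\tau^*(i,j)$ be the meeting time of lineages $i$ and $j$.

**Duality.** *Suppose that some keys are marked, and that a successor (predecessor) deletion passes the deleted key's mark to its successor (predecessor), if there is one. Then a deletion does not change whether there is a marked key between two given lineages.*

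Indeed, just before a successor deletion of $x$, no lineage occupies the gap immediately to the right of $x$. So $x$ and its successor lie on the same side of every lineage. If $x$ has no successor, it lies to the right of all lineages.

Define the *age* of a key as the time since the node now holding it was created. Nodes are older than their descendants. Hence key $j$ is an ancestor of key $l$ exactly when it is the oldest key with rank between $l$ and $j$ inclusive.

A successor deletion of $x$ leaves the successor with the greater of the two ages, since the successor is either in the right subtree of $x$ or an ancestor of $x$. Mark the nodes that existed at a given past time and apply duality. Except under the textbook rule, this shows that the greatest age between gaps $i$ and $j$ is $\tau^*(i,j)$. Thus, for $l<j$,
$$\text{key }j\text{ is an ancestor of key }l\iff \tau^*(l-1,j-1)<\tau^*(j-1,j).\tag{1}$$

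All lineages meet almost surely. To see this, note that a ring reduces the number of keys between the two extreme lineages if one of these keys dies and the birth falls in the leftmost lineage (coin right) or the rightmost lineage (coin left). So all lineages meet within $n$ rings with positive probability, and ergodicity gives the claim. It follows that the tree forgets its initial state, and (1) describes the steady state.

### The periodic system

Extend the keys to $\mathbb R$ with period $n$, and define lineages of the gaps $g_j=(x_j,x_{j+1})$, $j\in\mathbb Z$, by the same rules. A periodic lineage agrees with the original one as long as it stays inside $(0,n)$.

Let $\tau_j$ be the meeting time of the periodic lineages of $g_{j-1}$ and $g_j$. Marks in the periodic system wrap around instead of being lost, so they include the marks of the original system. By duality,
$$\text{age of key }j\ \le\ \tau_j.\tag{2}$$
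This also holds under the textbook rule, where a deletion either acts on ages as a successor deletion or leaves the remaining ages unchanged.

In Sections 3–5 all lineages are periodic.

## 3. One lineage

A *state* $\xi$ consists of the keys, a tagged gap and, for the alternating rule, the next coin. A lineage gives a Markov process $\xi_t$. Let $L_t$ be the left endpoint of its gap.

Let $W(\xi)$ be the least integer $K\ge1$ such that, for every integer $m\ge K$, each of $[L-m,L)$ and $(L,L+m]$ contains between $m/2$ and $2m$ keys. Periodicity gives $W\le n$. The tagged gap has length at most $W$. If the keys are the integers, then $W=1$.

Put $Y_k=L_{k+1}-L_k$. Let $Q_k$ be the greatest distance from $L_k$ reached by any point of the tagged gap during $[k,k+1]$, including the instants between a death and a birth. In the lemmas of Sections 3 and 4, $t$ and $k$ are integers and $W$ denotes $W(\xi_0)$.

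**Lemma 1.** *(a) For every integer $K\ge W$, $P(Q_k>K+k\text{ for some }k\ge0)\le Ce^{-cK}$.*

*(b) For $q\ge1$, $\|W(\xi_t)\|_q\le C_q(1+e^{-c_qt}W)$ and $\|Q_t\|_q\le C_qW$.*

*Proof.* Take $L_0=0$.

(a) During $[k,k+1]$ the lineage cannot cross a key that is alive throughout that period. Call such a key a barrier. Put $m=K+k$, and first suppose $m\le n$.

For $k=0$ there are at least $K/2$ keys within distance $K$ on each side, and each is a barrier with probability $e^{-1}$. For $k\ge1$, each slot independently produces a barrier in a given interval of length $m/2$ with probability at least $cm/n$. If the bounds on $Q_0,\dots,Q_{k-1}$ hold, then $|L_k|\le km$, so it suffices to have barriers in $O(k)$ fixed intervals of this length. The first violation therefore occurs at $k$ with probability at most $C(k+1)e^{-cm}$.

Now suppose $m>n$. Between rings of any one slot, the lineage is confined to an interval of length $n$. If that slot rings $j$ times, then $Q_k\le(2j+1)n$. So $Q_k>m$ forces every slot to ring more than $m/(3n)$ times, which has probability at most $(2/3)^{m/3}$. Summing over $k$ proves (a).

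Outside the event in (a), the gap stays in $[-R_k,R_k]$ up to time $k+1$, where
$$R_k=(k+1)(K+k).$$

(b) Let $t\ge1$ and $C(1+e^{-t/2}W)\le m<n$. Apply (a) with $K=\max(W,\lceil\delta m\rceil)$, where $\delta$ is a small constant. The two intervals of length $m$ next to $L_t$ are then sandwiched between members of a fixed family of $O(R_t)$ intervals $J\subset[-R_t-m-1,R_t+m+1]$ with integer endpoints and lengths $m\pm1$.

Each $J$ initially contains $N_0\le2m+CR_t$ keys. Its number of keys at time $t$ is a sum of independent indicators with mean $(1-e^{-t})|J|+e^{-t}N_0$. By our choice of constants, this mean lies in $[0.6m,1.5m]$. Chernoff bounds and summation over $m$ give $P(W(\xi_t)>m)\le Ce^{t-cm}$. Hence
$$\|W(\xi_t)\|_q\le C_q(t+e^{-t/2}W).$$
Choose a fixed $t$ with $C_qe^{-t/2}\le1/2$ and iterate by the Markov property. This proves the first bound, and the second then follows from (a). ∎

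**Lemma 2.** *For every $D$ and any two initial states, the laws of $(Y_k)_{k\ge t}$ differ in total variation by at most $C_D(W+W')^{C_D}(t+1)^{-D}$.*

*Proof.* Let $K\ge W+W'$ be a large integer. We couple two copies so that their increments agree after time $K^{22}$, except with probability $O(K^{-D})$ for every $D$. Taking $K=\lfloor t^{1/22}\rfloor$ gives the lemma, whose bound is trivial if this $K$ is too small.

*One attempt.* Call the pair *ready* if both values of $W$ are at most $\min(K,n-1)$ and, under the alternating rule, the next coins agree. Translate a ready pair so that both left endpoints are $0$, and restart the clock. Use the same rings, birth positions and coins in both copies. The configurations then differ only in their *old* keys, those present at the start.

Put $s=\lceil4\log K\rceil$, and let $\mathcal E$ be the following event.

- During $[0,1/K]$ no endpoint of either initial tagged gap dies. In this period there are exactly two births in $[-1,K]$ modulo $n$, at points $a\in(-1,0)$ and $b\in(0,1)$. The coin of $b$ says left.
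- The keys $a$ and $b$ survive until time $s$, and there is no other birth in $(-1,1)$ until then.

We have $P(\mathcal E)\ge cK^{-2}e^{-4s}\ge cK^{-18}$. The coin condition costs only a constant factor. Under the alternating rule, choose the order of the two births suitably and require an even number of other rings before $b$; a Poisson variable is even with probability at least $1/2$.

Let $\mathcal G_u$ be the event that, for every integer $k\ge u$, no old key of either copy in $[-R_k,R_k]$ is alive at time $k$. Given $\mathcal E$, the slots still holding old keys ring at rate at least $1/2$ after time $1/K$. Hence
$$P(\mathcal G_s^c\mid\mathcal E)\le C\sum_{k\ge s}R_ke^{-k/2}\le\tfrac12 .$$
Similarly $P(\mathcal G_K^c)\le Ce^{-cK}$.

On $\mathcal E$, both lineages are trapped in $(a,b)$ from time $1/K$ to time $s$. On $\mathcal E\cap\mathcal G_s$, both equal $(a,b)$ at time $s$. If both also obey the bounds of Lemma 1(a), they never touch an old key again and agree forever.

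Say that the attempt *succeeds* if the gaps agree at time $K$. Its success probability is at least $\frac12P(\mathcal E)-Ce^{-cK}\ge K^{-19}$. By the bound on $\mathcal G_K^c$, success followed by a later disagreement has probability at most $Ce^{-cK}$.

*Repetition.* Under the alternating rule, first run the copies independently until their next coins agree, which takes at most one ring. Then use common rings. Start an attempt at each multiple of $K$ at which the pair is ready, until one succeeds.

Suppose both values of $W$ are at most $K$ at time $jK$. By Lemma 1(b), this remains true at time $(j+1)K$ except with probability $C_qK^{-q}$, and the pair is then ready with probability at least $1/2$. So a lasting success occurs within $2K^{20}$ rounds, except with probability at most $e^{-K/2}+C_qK^{20-q}$. Here $q$ is arbitrary. ∎

**Lemma 3.** *There are numbers $v,\sigma$, depending on $n$ but bounded, and a translation-invariant function $h$ on states, with the following properties. The function $\Phi=L+h$ is nondecreasing in the tagged gap, $M_t=\Phi(\xi_t)+vt$ is a martingale, and*
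$$|h|\le CW^C,\qquad E(M_t-M_0)^2=\sigma^2t+O(W^C).\tag{3}$$
*Under the symmetric rules, $v=0$.*

*Proof.* Suppose that $|F|\le CW^C$ and that, for all $D$,
$$|E_\xi F(\xi_k)-E_{\xi'}F(\xi_k)|\le C_D(W+W')^{C_D}(k+1)^{-D}.\tag{4}$$
Take $\xi'=\xi_j$ and average, using Lemma 1(b). This shows that $E_\xi F(\xi_k)$ converges, with error at most $C_DW^{C_D}(k+1)^{-D}$. The limit does not depend on $\xi$. It is bounded in $n$, as we see by starting from a state with $W=1$.

By Lemmas 1 and 2 and Cauchy–Schwarz, (4) holds for $F(\xi)=E_\xi Y_0$. Call the limit $-v$, and put
$$\bar Y_k=Y_k+v,\qquad h(\xi)=\sum_{k\ge0}E_\xi\bar Y_k.$$
Then $|h|\le CW^C$ and $\Phi(\xi)=\lim_tE_\xi(L_t+vt)$. The martingale property follows. Monotonicity holds because lineages do not cross.

Next take $F(\xi)=E_\xi[\bar Y_0^2+2\bar Y_0h(\xi_1)]$, so that
$$E_\xi F(\xi_k)=E_\xi\bar Y_k^2+2\sum_{j\ge1}E_\xi\bar Y_k\bar Y_{k+j}.$$
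Conditioning at time $k+1$ bounds the $j$th summand by $C_DW^{C_D}j^{-D}$. Use this for $j>k$, and Lemma 2 for the remaining terms. This proves (4) for $F$. Call the limit $\sigma^2$. Now
$$E_\xi(M_1-M_0)^2=F(\xi)+E_\xi h(\xi_1)^2-h(\xi)^2,$$
and summing along the process gives (3).

Under a symmetric rule, reflection preserves the dynamics and exchanges the endpoints of the gap. The expected gap length stays bounded in time, so $v=-v$. ∎

Burkholder's inequality and Lemma 1(b) also give
$$\|L_t-L_0+vt\|_q\le C_qW^C\sqrt t.\tag{5}$$

## 4. Two lineages

From now on, all lineages use the same keys and coins. Their *distance* is the distance between their left endpoints.

In the *free model*, keys die independently at rate 1 and are born at rate 1 per unit length. The coins are independent and fair under the symmetric rules, and all say left otherwise. Disjoint regions evolve independently in this model.

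**Lemma 4.** *(a) Let $J$ consist of one or two intervals, disjoint modulo $n$, of total length $\ell\ge1$ and containing at most $3\ell$ keys. The history of deaths, births and coins in $J$ up to time $t\ge1$ is within total variation distance $C\ell^2t/n$ of that in the free model.*

*(b) For two lineages at initial distance $0<d\le n/2$, with $W$ the larger of their initial values,*
$$|E(M_t-M_0)(M'_t-M'_0)|\le CW^C\big(\sqrt t+t^3d^{-1/8}\big).\tag{6}$$

*Proof.* (a) When $J$ holds $N$ keys, its transition rates differ from the free rates by $O(N\ell/n)$ in total. Also $EN^2\le C\ell^2$ at all times. This proves the claim apart from the alternating coins.

For those, note that the rings affecting $J$ have rate $\mu\le N+\ell$, and the other rings have rate $n-\mu$. Condition on the births and deaths in $J$. The parities of the numbers of other rings in successive holding periods are then independent. A period of length $w$ has parity bias $e^{-2(n-\mu)w}$, whose mean is $\mu/(2n-\mu)\le\mu/n$. The expected sum of the biases, over periods beginning before time $t$, is therefore $O(\ell^2t/n)$. Unbiased parities would give independent fair coins, so (a) follows.

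(b) Put $S=L_t-L_0$ and $S'=L'_t-L'_0$. We claim that $|\operatorname{Cov}(S,S')|\le CW^3t^3d^{-1/8}$. This follows from $\|S\|_4,\|S'\|_4\le CWt$ if $d^{1/4}\le CW$.

Otherwise apply (a) to windows of radius $\lceil d^{1/4}\rceil$ around the two starting points. A lineage is determined by the history of its window until it leaves that window. By Lemma 1(b), it leaves with probability at most $CWtd^{-1/4}$. So the law of $(S,S')$ is within $CWtd^{-1/4}$ of the product of its marginals, and the fourth moment bounds give the claim.

Finally, $\operatorname{Var}S,\operatorname{Var}S'\le CW^Ct$ by (3). Adding the terms $h(\xi_t)$ and $h(\xi'_t)$ therefore changes the covariance by at most $CW^C\sqrt t$. ∎

We also need a bound for nearby lineages.

**Meeting bound.** *For fixed $m$ and large $n$, two lineages at distance at most $m$, both with $W\le m$, meet within time 1 with probability at least $c(m)>0$.*

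It suffices that their two outer endpoints survive, that the at most $2m$ keys between them die, and that no key is born between the outer endpoints.

**Lemma 5.** *Under every rule, $\sigma\ge c$. Under the one-sided rules, $v\to1$ and $\sigma^2\to2$ as $n\to\infty$.*

*Proof.* Suppose $\sigma^2t_1\le1$. Start with keys at the integers and lineages at $0$ and $m$. By (3), $\|L_t-L_0+vt\|_2\le C$ for $t\le t_1$. Take $m$ to be a large absolute constant. Then for each $t<t_1$, with probability at least $1/2$, the lineages are distinct, are within distance $2m$, and have $W\le m$. So they first meet in $(t,t+1]$ with probability at least $c(2m)/2$. These events are disjoint, so $t_1\le2/c(2m)$. This proves $\sigma\ge c$.

Now let all coins say left. Then $L_t$ moves only when its key dies, and it jumps to the next key on the left. Start with $L_0=0$ and the other keys independent and uniform, so that $W$ has bounded moments. For fixed $t$, Lemmas 1 and 4(a) show that $L_t$ converges, in law and with moments, to its analogue in the free model with Poisson initial keys.

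In that model the keys, with their lifetimes, form a Poisson process in the position variable. The past of $L$ depends only on keys at or to the right of its current position. Hence its jump lengths and holding times are independent exponentials of mean 1. So $-L_t$ has mean $t$ and variance $2t$.

By (3), for finite $n$ the mean is $vt+O(1)$ and the standard deviation is $\sigma\sqrt t+O(1)$. Let $n\to\infty$ and then $t\to\infty$. ∎

## 5. Meeting probabilities

Fix a scale $r$ with $r_0\le r\le n$, where $r_0$ is a large constant. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(r^{-D})$ for every $D$.

Divide time into blocks of length $T=\lceil r^{1/1000}\rceil$. All stopping times in this section are multiples of $T$. Call a state *typical* if $W\le r^\varepsilon$. We fix $\varepsilon>0$ so small that the factors $CW^C$ in (3) and (6) are at most $T^{1/4}$ for typical states.

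Consider at most four lineages with typical initial states. Let $\zeta$ be the first block time that is at least $r^3$ or at which one of them is atypical. Write $\Delta$ for an increment over a block. From a typical state, $\|\Delta M\|_q\le C_qT^{3/2}$. By Lemma 1, w.o.p. $\zeta\ge r^3$ and, in every block before $\zeta$, each gap and each $M$ moves by at most $T^2$.

For two ordered lineages, $B=M'-M$ is a nonnegative martingale that vanishes once they meet. In typical states it differs from their distance by at most $2T^{1/4}$.

Call a block before $\zeta$ *close* if, at its start, some pair that has not met has $B\le T^{25}$. Consider a block before $\zeta$ at whose start no pair has met and all distances are at most $n/2$. By (3) and (6),
$$E[\Delta M^i\Delta M^j\mid\text{past}]=\begin{cases}\sigma^2T\,\mathbf 1_{i=j}+O(T^{3/4})&\text{if the block is not close,}\\ O(T)&\text{if it is close.}\end{cases}\tag{7}$$

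**Lemma 6.** *The expected number of close blocks is at most $CT^{50}$.*

*Proof.* It suffices to treat one pair. We first show that, conditionally on the start of a close block,
$$E(\Delta B)^2+P(\text{the pair meets in the block})\ge c.\tag{8}$$
Choose a large constant $m$, and then a constant $t_0$ much larger than $m$. Look at the pair $t_0$ time units before the end of the block. By Lemma 1(b), with probability at least $1/2$ both lineages have $W\le m$ and their distance is at most $n/2$.

If the distance is at least $t_0^{24}$, then (3), (6) and Lemma 5 show that the remaining increment of $B$ has variance at least $2\sigma^2t_0-Cm^C\sqrt{t_0}\ge1$. Otherwise the meeting bound applies. This proves (8).

The process $1-\exp(-B/T^{25})+\mathbf 1\{\text{not met}\}$ is a supermartingale with values in $[0,2]$. We have $e^{-x}-1+x\ge c\min(x^2,1)$, and the moment bounds give $E[(\Delta B)^2;|\Delta B|>T^{25}]=o(1)$. By (8), its expected decrease in a close block is at least $cT^{-50}$. ∎

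**Lemma 7.** *Let $\kappa\le\zeta$ be a stopping time such that, at earlier block times, no pair has met and all distances are at most $n/2$. Let $\mathbf M$ be the vector of martingales. Let $f(t,m)$ be smooth on $\{m_1\le m_2\le\cdots\}$, with second derivatives in $m$ bounded by $a$. Suppose its third derivatives in $m$, and $\partial_t\nabla f$ and $\partial_t^2f$, are bounded by $aT^{-5}$. If*
$$\partial_tf+\tfrac12\sigma^2\textstyle\sum_i\partial_{m_i}^2f=0$$
*at $(t,\mathbf M_t)$ for all block times $t<\kappa$, then*
$$|Ef(\kappa,\mathbf M_\kappa)-f(0,\mathbf M_0)|\le Ca\big(T^{-1/4}E\kappa+T^{51}\big).$$

*Proof.* Expand each increment to first order in time and second order in space. The remainder has expectation $O(a)$, and the terms linear in $\Delta\mathbf M$ have mean zero. By (7), the other terms contribute $O(aT)$ in a close block and $O(aT^{3/4})$ in any other block. Sum over the $\kappa/T$ blocks and use Lemma 6. ∎

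**Lemma 8.** *Let $\tau$ be the meeting time of two lineages with typical initial states. Then $P(\tau>r^2)\le C(1+B_0)/r$.*

*If $v=0$, the same bound holds for the probability that a given lineage with typical initial state reaches distance $r/10$ from its starting point by time $\tau$.*

*Proof.* We may assume $B_0<r/4$. Let $\kappa$ be the minimum of $\zeta$ and the first block time at which the pair has met or $B\ge r/4$. Optional stopping gives $P(B_\kappa\ge r/4)\le4B_0/r$. Together with the moment bounds on the last increment, it also gives $EB_\kappa^2\le rB_0+C$.

By (7) and Lemma 6, $EB_\kappa^2\ge\sigma^2E\kappa-CT^{51}$. Hence $E\kappa\le C(1+B_0)r$. It follows that $\tau\le\kappa\le r^2$ except with probability $C(1+B_0)/r$.

Let $M''$ be the martingale of the given lineage. By (3) and Doob's inequality, its maximal displacement at block times up to $\kappa$ exceeds $r/20$ with probability at most $CE\kappa/r^2$. Up to that time, w.o.p. its gap stays within $2T^2$ of the latest block value of $M''$. ∎

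The next lemma produces the constant in Theorem 2.

**Lemma 9.** *Let $r\le n/100$. Consider three distinct ordered lineages with typical initial states, and put $A=M^2-M^1$ and $B=M^3-M^2$. Suppose $r/2\le A_0\le2r$ and $B_0\le T$. The probability that the first two meet strictly before the last two is*
$$\frac{3\sqrt3}{2\pi}\log\frac{A_0+B_0}{A_0}+O\left(\frac{1+B_0}{r}\Big(\frac1{\log^2r}+\frac1{\log^2(n/r)}\Big)\right).$$

*Proof.* Put
$$\omega=e^{i\pi/3},\qquad z=\frac{A+\omega B}{|A_0+\omega B_0|},\qquad \Lambda=\min\Big(T^{1/20},\frac n{8r}\Big).$$
Then $z$ lies in the wedge $0\le\arg z\le\pi/3$, and $|z_0|=1$. Let $\kappa$ be the minimum of $\zeta$ and the first block time at which two lineages have met or $|z|\notin(1/\Lambda,\Lambda)$. At earlier block times all distances are at most $n/2$.

By (7), the product $AB$ has drift $-\sigma^2T+O(T^{3/4})$ in a block that is not close. Thus
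$$0\le EA_\kappa B_\kappa\le A_0B_0-\tfrac12\sigma^2E\kappa+CT^{51},$$
and $E\kappa\le C(1+B_0)r$.

As a function of $m$, $z$ is proportional to $-m_1+(1-\omega)m_2+\omega m_3$. The squares of these coefficients sum to zero, so holomorphic functions of $z$ are harmonic in $m$. We use
$$f_1=\arg z,\qquad f_2=\operatorname{Re}\big[(\log z)^2\big]=\log^2|z|-(\arg z)^2.$$
Multiply both by a smooth radial cutoff that equals $0$ for $|z|\le1/(4\Lambda)$ and $1$ for $|z|\ge1/(2\Lambda)$. W.o.p. the cutoff equals 1 at time $\kappa$.

Lemma 7 applies with $a=C\Lambda^3/r^2$. Its error term is $O(\beta)$, where $\beta=(1+B_0)r^{-1}T^{-1/10}$. Writing $\theta_0=\arg z_0=O(B_0/r)$, we get
$$Ef_1(\mathbf M_\kappa)=\theta_0+O(\beta),\qquad Ef_2(\mathbf M_\kappa)\le C\beta.$$
Since $(\arg z)^2\le\frac\pi3\arg z$, these two estimates imply
$$P\big(|z_\kappa|\notin(1/\Lambda,\Lambda)\big)\le\frac{C(1+B_0)}{r\log^2\Lambda}.$$
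Also $P(\kappa=\zeta)\le C(1+B_0)/r^2$, by the bound on $E\kappa$.

Outside these two events, exactly one adjacent pair has met at time $\kappa$. Then $f_1=\pi/3$ if it is the first pair, and $f_1=0$ if it is the second. The required probability is therefore $\frac3\pi\theta_0$, up to the stated error. Finally,
$$\theta_0=\frac{\sqrt3}2\log(1+B_0/A_0)+O(B_0^2/r^2).\qquad∎$$

### Stationary initial keys

We apply these lemmas to the gaps $g_j$ of the present keys. Write $\Phi_j$ for $\Phi$ with $g_j$ tagged. The $n+1$ spacings of independent uniform keys are exchangeable. Chernoff bounds and (3) therefore give, for integers $0\le j<j+r\le n$,
$$\|W(g_j)\|_q\le C_q,\qquad \|x_{j+r}-x_j-r\|_q+\|\Phi_{j+r}-\Phi_j-r\|_q\le C_q\sqrt r.\tag{9}$$
In particular, at every scale a given gap is typical w.o.p., and $\Phi_j-\Phi_{j-1}$ has bounded moments. Lemma 8 yields
$$P(\tau_j>s)\le C/\sqrt s\qquad(1\le s\le n^2).\tag{10}$$

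## 6. Proof of Theorem 2

Fix $l$ and put $d=\min(l,n+1-l)$. For $j=l+r\le n$, let $p_r$ be the probability that key $j$ is an ancestor of key $l$.

**A uniform bound.** We claim that $p_r\le C/r$. We may assume $r\ge r_0$. Put $i=l+\lfloor r/3\rfloor$ and $i'=l+\lfloor2r/3\rfloor$. By (9), w.o.p. the gaps $g_i$ and $g_{i'}$ are farther than $r/4$ from each other and from $\{0,n\}$.

If key $j$ is an ancestor of key $l$, then (1) and (2) give $\tau^*(i,i')<\tau_j$. So the periodic lineage of $g_i$ or of $g_{i'}$ moves by $r/10$ before time $\tau_j$. Lemma 8 proves the claim.

**The main term.** Let $r_0\le r\le d/100$. Apply Lemma 8 at scale $d$. Except with probability $O(1/d)$, the periodic lineages of $g_{l-1}$, $g_{j-1}$ and $g_j$ stay inside $(0,n)$ up to time $\tau_j$. In that case we may use them in (1).

Put $a_r=\Phi_{l+r-1}-\Phi_{l-1}$ and $\log^+x=\log\max(x,1)$. By (9), the hypotheses of Lemma 9 hold w.o.p., with $A_0=a_r$ and $A_0+B_0=a_{r+1}$. Averaging over the keys gives
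$$p_r=\frac{3\sqrt3}{2\pi}E\big[\log^+a_{r+1}-\log^+a_r\big]+O\left(\frac1{r\log^2r}+\frac1{r\log^2(n/r)}+\frac1d\right).$$
The errors sum to $O(1)$ over $r_0\le r\le d/100$. The main terms telescope, and $E\log^+a_r=\log r+O(1)$ by (9).

By the uniform bound, the other values of $r$ contribute $O(1+\log(n/d))$. The expected number of ancestors of rank greater than $l$ is thus
$$\frac{3\sqrt3}{2\pi}\log n+O\big(1+\log(n/d)\big).$$
By reflection, the same holds for ancestors of smaller rank. This proves the formula for $EX_{n,l}$. Its error terms sum to $O(n)$ over $l$, which gives the path length. ∎

## 7. Proof of Theorem 1

In this section "w.o.p." refers to the scale $n$. Depths are less than $n$, so the exceptional events may be ignored.

After $n^2$ updates, w.o.p. every initial key has been replaced. We may therefore assume that the keys are stationary during the last $4n^2$ updates, with an arbitrary tree at the start of that period. Run both one-sided rules from this tree.

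The *spine* is the path from the root to the minimum key. We show that spine keys account for almost all of the depth, and then count them.

### Step 1. Locating spine keys

All coins say left. So the left endpoint of a lineage in $(0,n)$ is $\max(L_t,0)$, where $L_t$ belongs to the periodic lineage. Let $\rho_j=\tau^*(0,j)$ be the time at which this endpoint reaches $0$ for lineage $j$. By (5) and (9), w.o.p., for all $0\le j\le n$ and $t\le2n$,
$$L^{(j)}_t=j-vt+O(n^{0.51}),\qquad \rho_j=j/v+O(n^{0.51}).\tag{11}$$
Since $v\to1$, w.o.p. all lineages meet within $2n^2$ updates. By (1), key $j$ is then on the Hibbard spine exactly when $\rho_{j-1}<\rho_j$. Two lineages reach $0$ at the same ring only if they have already met. Hence, w.o.p.:

**(I)** If $1\le i<j\le n$ and the periodic lineages $i$ and $j$ have not met by time $\rho_j$, there is a spine key with rank in $(i,j]$.

**(II)** Every $\lceil n^{0.52}\rceil$ consecutive ranks contain a spine key.

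By stationarity and a union bound, w.o.p. (II) also holds after each of the last $2n^2$ updates.

Now regard spine keys as marked. Under both rules, a deleted spine key passes its mark to its successor, and a newly inserted minimum receives a mark. Under the textbook rule, deleting the minimum may create further marks, all in its former right subtree. There are no other changes. So the textbook spine contains the Hibbard spine, and (I) and (II) hold for both rules.

New marks are created only below the second smallest spine key. By (II), during the last $2n^2$ updates they are w.o.p. created only at positions below $n^{0.53}$. Suppose key $j$ is on the spine. By duality, a marked key separates lineages $j-1$ and $j$ for as long as they stay above $n^{0.53}$. So for fixed $\eta\in(0,1/10)$, (11) shows that w.o.p., under both rules:

**(III)** Every spine key of rank $j\ge n^{0.55}$ has $\tau_j>(1-\eta)j$.

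### Step 2. Nearby ancestors are few

We claim that the expected number of ancestors of key $l$ within $n^{0.55}$ ranks of $l$ is $O(n^{0.43})$.

Put $u=\lceil n^{1/4}\rceil$. By (2) and (10), the expected number of keys in this range with age greater than $u$ is $O(n^{0.55-1/8})$.

To bound the younger ancestors, place a token on a key at time $u$ before the present, and run forward. When its key is deleted, move the token to an adjacent key whose age after the deletion is at least as great. Away from the boundary this is always possible. A successor deletion gives the successor such an age. If instead the left subtree is empty, the predecessor is an ancestor and so is older.

W.o.p., for each of the $u$ time units, every subinterval of length $n^{0.01}$ contains a key that is present throughout that unit. The token cannot pass such a key, so it moves by at most $un^{0.01}$ in total. Hence every subinterval of length $n^{0.3}$ now contains a key of age greater than $u$.

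Ancestors of age at most $u$ therefore lie within distance $n^{0.3}$ of $x_l$. W.o.p. there are $O(n^{0.3})$ keys there. This proves the claim.

Every spine key of rank greater than $l$ is an ancestor of key $l$. All other ancestors lie in the range between the consecutive spine keys that enclose $l$. By (II) and the claim, uniformly in $l$,
$$E\big|X_{n,l}-\#\{\text{spine keys of rank}>l\}\big|=O(n^{0.43}).\tag{12}$$
The claim for $l=1$, together with (III) and (10), also gives
$$E\,\#\{\text{spine keys of rank}\le\eta n\}\le C\sqrt{\eta n}+O(n^{0.43}).\tag{13}$$

### Step 3. Counting spine keys

Fix $\alpha\in(0,1/(1+\eta)]$, and use Section 5 at scale $r=\sqrt{\alpha n}$. Let $N$ be the number of spine keys with rank in $I=(r^2,(1+\eta)r^2]$, and put $\nu=\eta r/\sqrt{2\pi}$. We show that
$$\limsup_{n\to\infty}E|N/\nu-1|\le C\sqrt\eta,\tag{14}$$
where $C$ does not depend on $\alpha$ or $\eta$.

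Choose a smooth, odd, nondecreasing function $\varphi$ that equals 1 on $[\eta,\infty)$. Let $t_\pm$ be $(1\pm2\eta)r^2$, rounded down to a multiple of $T$. With $G$ standard normal, define for $s\le t_\pm$
$$f_\pm(s,b)=E\,\varphi\left(\frac{b+\sigma\sqrt{2(t_\pm-s)}\,G}{r}\right).$$
Then $f_\pm(s,0)=0$, and $f_\pm(s,m_2-m_1)$ satisfies the hypotheses of Lemma 7 with $a=C_\eta/r^2$.

The function $\varphi'$ has integral 2 and is supported in $[-\eta,\eta]$. Differentiating in $b$ and using $\sigma^2\to2$, we obtain for large $n$
$$f_-(0,b)\le(1+C\eta)\frac{b}{r\sqrt{2\pi}}\quad(b\ge0),\qquad f_+(0,\eta r)\ge(1-C\eta)\frac{\eta}{\sqrt{2\pi}}.\tag{15}$$

In the following uses of Lemma 7, we stop at $t_\pm$ or at the first block time by which two lineages have met. We also stop at $\zeta$ or when a distance exceeds $n/2$, but w.o.p. neither of these occurs by time $t_\pm$.

*Upper bound.* For $j\in I$, let $B$ be the martingale of the pair $g_{j-1},g_j$. By (10), $E\kappa\le Cr$. Lemma 7, averaged over the keys, gives
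$$E\varphi(B_{t_-}/r)=Ef_-(0,B_0)+o(1/r).$$

If $B_{t_-}\ge\eta r$, then $\varphi(B_{t_-}/r)=1$. The event that the pair has not met at time $t_-$ and $B_{t_-}<\eta r$ has probability at most $C/r$, by (10). From a typical state of this kind, Lemma 8 at scale $\sqrt\eta\,r$ bounds the chance of surviving a further time $\eta r^2$ by $C\sqrt\eta$. Therefore
$$P\big(\tau_j>(1-\eta)r^2\big)\le(1+C\eta)\frac{E(\Phi_j-\Phi_{j-1})}{r\sqrt{2\pi}}+\frac{C\sqrt\eta}{r}+o(1/r).$$
Sum over $j\in I$. By (III) and (9), $EN\le(1+C\sqrt\eta)\nu$ for large $n$.

*Lower bound.* Divide $I$ into $(1+o(1))r$ cells of $\lceil\eta r\rceil$ ranks, discarding a remainder. For the $k$th cell $(i,j]$, let $B^{(k)}$ be the martingale of the pair $g_i,g_j$, and put
$$Z_k=\varphi\big(B^{(k)}_{t_+}/r\big)\in[0,1].$$
If $Z_k>0$, the pair has not met by time $t_+$. By (11) and (I), w.o.p. $N\ge\sum_kZ_k$.

By (9), $B_0^{(k)}/r\to\eta$ in probability, uniformly in $k$. Lemma 7 with $\kappa\le t_+$ gives $EZ_k=f_+(0,\eta r)+o(1)$.

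Now take two cells at least $n^{2/3}$ ranks apart. By (11), w.o.p. the middle two of their four lineages do not meet by time $t_+$. The product $f_+(s,m_2-m_1)f_+(s,m_4-m_3)$ also satisfies the hypotheses of Lemma 7, and it vanishes when either cell's pair has met. Hence, uniformly over such cells,
$$EZ_kZ_{k'}=f_+(0,\eta r)^2+o(1).$$
All but a vanishing fraction of pairs of cells are this far apart, so $\operatorname{Var}\sum_kZ_k=o(r^2)$. By (15), $N\ge(1-C\eta)\nu$ with probability tending to 1.

Since $E|N-\nu|=EN-\nu+2E(\nu-N)^+$, the two bounds prove (14).

### Step 4. Conclusion

Apply (14) with $\alpha=(1+\eta)^{-k}$ for $k=1,2,\dots$, stopping when $\alpha\le\eta$. For each of these finitely many ranges,
$$\nu=(1+O(\eta))\sqrt{2/\pi}\,\Big(\sqrt{(1+\eta)\alpha n}-\sqrt{\alpha n}\Big).$$
Sum over the ranges above $l$. The range containing $l$ contributes $O(\eta\sqrt n)$ in expectation, and (13) covers the smallest ranks. With (12) we obtain
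$$\limsup_{n\to\infty}\ \frac1{\sqrt n}\max_lE\left|X_{n,l}-\sqrt{2/\pi}\,\big(\sqrt n-\sqrt l\big)\right|\le C\sqrt\eta .$$
Letting $\eta\to0$ proves the first assertion. Since $\int_0^1(1-\sqrt x)\,dx=\frac13$, the average depth is asymptotic in $L^1$ to $\frac13\sqrt{2n/\pi}=\sqrt{2n/(9\pi)}$. ∎

## References

1. S. R. Arora and W. T. Dent, Randomized binary search technique, *Comm. ACM* 12 (1969), 77–80.
2. R. Arratia, *Coalescing Brownian motions on the line*, Ph.D. thesis, University of Wisconsin, 1979.
3. R. A. Baeza-Yates, A trivial algorithm whose analysis is not: a continuation, *BIT* 29 (1989).
4. J. Culberson and J. I. Munro, Explaining the behaviour of binary search trees under prolonged updates: a model and simulations, *Comput. J.* 32 (1989), 68–75.
5. J. Culberson and J. I. Munro, Analysis of the standard deletion algorithms in exact fit domain binary search trees, *Algorithmica* 5 (1990), 295–311.
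6. L. Devroye and R. Neininger, Distances and finger search in random binary search trees, *SIAM J. Comput.* 33 (2004), 647–658.
7. J. L. Eppinger, An empirical study of insertion and deletion in binary search trees, *Comm. ACM* 26 (1983), 663–669.
8. M. I. Gordin, The central limit theorem for stationary processes, *Soviet Math. Dokl.* 10 (1969), 1174–1176.
9. R. Grübel and N. Stefanoski, Mixed Poisson approximation of node depth distributions in random binary search trees, *Ann. Appl. Probab.* 15 (2005); arXiv:math/0503738.
10. T. N. Hibbard, Some combinatorial properties of certain trees with applications to searching and sorting, *J. ACM* 9 (1962), 13–28.
11. A. T. Jonassen and D. E. Knuth, A trivial algorithm whose analysis isn't, *J. Comput. System Sci.* 16 (1978), 301–322.
12. G. D. Knott, *Deletion in binary storage trees*, Ph.D. thesis, Stanford University, 1975.
13. D. E. Knuth, *The Art of Computer Programming, Vol. 3: Sorting and Searching*, 2nd ed., Addison-Wesley, 1998.
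14. W. Panny, Deletions in random binary search trees: a story of errors, *J. Statist. Plann. Inference* 140 (2010), 2335–2345.
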